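\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}

\begin{document}

\title{Tomography of birefringent media\\ without the geometric optics approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the recovery of an anisotropic dielectric tensor from electromagnetic waves that are generated and observed outside a body during a finite time. The waves obey the exact Maxwell system. We prove uniqueness, and H\"older stability with any exponent below one, in a full $C^N$-neighborhood of every non-trapping isotropic medium and of every homogeneous crystal. Caustics are allowed, and nothing is assumed about the principal axes of the tensor or the multiplicity of characteristics. The gyrotropic tensors that are invisible in polarization tomography are determined as well. A similar theorem is proved for the density and all 21 elastic moduli of a body close to a homogeneous isotropic one.
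\end{abstract}

\section{Introduction}

We start with the physical setting. A transparent nonmagnetic medium is described by its dielectric tensor $\varepsilon(x)$, a positive definite Hermitian $3\times3$ matrix which is real in the absence of gyrotropy. In suitable units, the electromagnetic field satisfies
$$
\varepsilon\,\partial_tE-\curl H=0,\qquad \partial_tH+\curl E=0
\eqno{(1.1)}
$$
away from the sources. The tensor is unknown in a bounded domain $D\subset\R^3$. The aim of optical tomography is to find it by sending waves into $D$ and observing them outside.

Polarization tomography treats this question in an asymptotic model due to Kravtsov, see Section 5.1 of \cite{Sh}. One puts
$$
\varepsilon=n^2I+k^{-1}\chi,
\eqno{(1.2)}
$$
where $k$ is the wave number, and lets $k\to\infty$. Light then travels along geodesics of the known metric
$$
n^2(x)|dx|^2,
\eqno{(1.3)}
$$
and $\chi$ enters only an ordinary differential equation for the polarization. Novikov and Sharafutdinov \cite{NS} proved that the solution operators of this equation determine a small $\chi$ if the metric is non-trapping, has small curvature, and makes $D$ strictly convex. Their uniqueness holds up to an obstruction: certain gyrotropic tensors, called potential fields, leave no trace in the data. Later work on the model gave generic local uniqueness \cite{Ho}. In the presence of a strictly convex function, it also gave global uniqueness in dimensions at least five \cite{PSUZ} and injectivity of the linearized problem for symmetric tensors in dimensions at least three \cite{UZ}.

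In (1.2) the anisotropy is as small as the wavelength. Much less is known for the system (1.1) with a fixed anisotropic tensor. The uniqueness theorems of \cite{OPS,KLS,KSU} require the dielectric and magnetic tensors to be proportional, so that both polarizations have the same speed. For a nonmagnetic medium this excludes anisotropy. Without proportionality there are results on boundary determination \cite{HT}. A recent preprint \cite{OA}, which we do not use, treats the electrostatic problem; there $\varepsilon$ can be determined only up to a diffeomorphism. The difficulty with (1.1) is birefringence. The two wave speeds differ in most directions, but they merge along the optic axes and wherever the medium becomes isotropic. For a smooth perturbation of $n^2I$ this may happen on a very irregular set, and no geometric optics parametrix is available.

Our main result is a local uniqueness and stability theorem for (1.1) itself. Let $\varepsilon_0$ be either $n^2I$, where no geodesic of (1.3) is trapped in $\bar D$, or an arbitrary constant tensor. Then any two smooth Hermitian tensors $\varepsilon_1,\varepsilon_2$ that are $C^N$-close to $\varepsilon_0$ and coincide outside $D$ satisfy
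$$
\|\varepsilon_2-\varepsilon_1\|_{H^{-s}}\le C\,\|\Lambda^T_2-\Lambda^T_1\|_{H^1_0\to L^2}.
\eqno{(1.4)}
$$
Here $\Lambda^T_i$ maps a source outside $\bar D$ to the field it produces there up to a finite time $T$. Theorem 7.1 contains the precise statement. It covers every pair of tensors in the neighborhood, with no genericity or structure assumption. It needs no convexity or curvature condition, and conjugate points are allowed. There is no gauge: the obstruction found in \cite{NS} belongs to the asymptotic model only.

Two limitations should be noted. Our data contain all frequencies and all reflected waves, so they are richer than the data of \cite{NS}. The theorem is local, and we make no claim about two arbitrary tensors.

Linearization at $\varepsilon_0$, as in \cite{SU3}, compares a medium with $\varepsilon_0$ but does not compare two unknown media with each other. For (1.4) we need an estimate that is uniform over media of variable multiplicity. We test $\varepsilon_2-\varepsilon_1$ against the product of an incoming wave in the first medium and an outgoing wave in the second, the two waves crossing at a large angle. Such pairs of rays are familiar from linearized seismic imaging \cite{BB,St,SH} and from backscattering \cite{SU1}, where one works with parametrices. We use exact solutions instead, and we only need to know roughly where they are concentrated. This follows from an energy argument that is insensitive to the splitting of characteristics.

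If the background has caustics, the two waves may meet again. For nearly opposite rays, however, every other meeting involves a strictly lower frequency of $\varepsilon_2-\varepsilon_1$, and its contribution is absorbed when $s$ is large. This proves (1.4) modulo a compact term. That term is removed by a compactness argument of the kind used in \cite{SU2}, once the linearized problem is known to be injective. We prove injectivity by passing to zero frequency, where the problem splits into a chain of problems of Calder\'on type.

In Section 2 we pose the problem for a general symmetric hyperbolic system and introduce a visibility condition. Wave packets are constructed in Section 3, and Section 4 gives the estimate modulo a compact term. Visibility for the Maxwell system is verified in Section 5. The linear problem is solved in Section 6 and the nonlinear one in Section 7. Section 8 treats elastic waves.

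\section{Statement of the problem and notation}

The dot denotes the bilinear product of complex vectors, and $(\cdot,\cdot)$ is the scalar product of $L^2(\R^3)$. By $C_b^\infty$ we denote the Fr\'echet space of functions on $\R^3$ that are bounded together with all derivatives.

Fix constant Hermitian $d\times d$ matrices $B_1,B_2,B_3$ and put $B(\xi)=\sum\xi_lB_l$. A {\it medium} is a Hermitian matrix function $A\in C_b^\infty$ with a positive lower bound. It defines the operator
$$
L_A=A(x)\partial_t+B(\partial_x).
\eqno{(2.1)}
$$
The Maxwell system corresponds to
$$
A=\diag(\varepsilon,I),\qquad B(\xi)(E,H)=(-\xi\times H,\ \xi\times E).
\eqno{(2.2)}
$$
The solution group $U_A(t)$ of $L_Au=0$ is unitary for the product $(u,v)_A=(Au,v)$. By the standard energy estimates, its norm in $H^k$ is at most $C_ke^{C_k|t|}$. The constants are uniform on $C_b^\infty$-bounded sets of media with a common lower bound.

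Let $\Omega$ be any bounded open set containing $\bar D$, and put ${\cal O}=\Omega\setminus\bar D$. For a source $f$ supported in $(0,T)\times{\cal O}$, solve $L_Au=f$, $u|_{t=0}=0$, and let $\Lambda_A^Tf$ be the restriction of $u$ to $(0,T)\times{\cal O}$. The inverse problem is to recover $A$ in $D$ from $\Lambda_A^T$. The distance between the data of two media is
$$
\cD_T=\cD_T(A,A')=\|\Lambda^T_A-\Lambda^T_{A'}\|_{H^1_0((0,T)\times{\cal O})\to L^2((0,T)\times{\cal O})}.
$$
It is nondecreasing in $T$.

Suppose that $F=A'-A$ is supported in $\bar D$, and let $t_-<t_+\le t_-+T$. Let $f\in C_0^\infty((t_-,t_-+T)\times{\cal O})$, let $f'$ be supported in $\R\times{\cal O}$, and let
$$
L_Aw=f,\quad w(t_-)=0;\qquad L_{A'}w'=f',\quad w'(t_+)=0.
$$
If $\tilde w$ solves the first problem with $A'$ in place of $A$, then $L_{A'}(w-\tilde w)=F\partial_tw$. We multiply this equation by $w'$ and integrate by parts to get
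$$
\Big|\int_{t_-}^{t_+}(F\partial_tw,w')\,dt\Big|
\le \cD_T\,\|f\|_{H^1}\,\|f'\|_{L^2((t_-,t_+)\times{\cal O})}.
\eqno{(2.3)}
$$
The same equation shows that $\cD_T\le C\|F\|_{L^\infty}$, so the data depend continuously on the medium in the chosen norm.

All geometric notions below refer to a fixed background medium $A_0$. Put $P=\tau A_0(x)+B(\xi)$. A point $(t,x,\tau,\xi)$ is {\it characteristic} if $\det P=0$, and the vectors of $\ker P$ are its {\it polarizations}. It is {\it regular} if, in addition, $\tau=-\lambda(x,\xi)\ne0$ for an eigenvalue $\lambda$ of $A_0^{-1}B(\xi)$ of locally constant multiplicity. Such a $\lambda$ is smooth. A {\it ray} is a curve of regular points along which $\tau$ is constant and $\dot x=\partial_\xi\lambda$, $\dot\xi=-\partial_x\lambda$. If we extend a polarization $e$ to a smooth eigenvector and differentiate $Pe=(\tau+\lambda)A_0e$, we obtain, at a regular point,
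$$
(dP)e\cdot\bar e=(A_0e\cdot\bar e)\,d(\tau+\lambda).
\eqno{(2.4)}
$$

We measure covectors by a function $\omega(x,\eta)=c(x)|\eta|$, where $c\in C_b^\infty$ and $\inf c>0$. Let $x_0\in\bar D$ and $\eta\ne0$. A {\it scattering pair} at $(x_0,\eta)$ consists of two rays $(x(t),\xi(t))$ and $(x'(t),\xi'(t))$ with the same $\tau$, defined on an interval $[t_-,t_+]$ with $t_-<0<t_+$, such that

(i) $x(0)=x'(0)=x_0$ and $\xi'(0)-\xi(0)=\eta$;

(ii) $x(t_-)\notin\bar D$ and $x'(t_+)\notin\bar D$;

(iii) $\dot x(t)\ne\dot x'(t)$ whenever $x(t)=x'(t)$;

(iv) $\omega(x(t),\xi'(t)-\xi(t))<\omega(x_0,\eta)$ whenever $x(t)=x'(t)$ and $t\ne0$.

\noindent
Multiplying $\tau,\xi,\xi'$ by a real number $r\ne0$, we get a scattering pair at $(x_0,r\eta)$ with the same polarizations.

Let $\cF$ be a complex linear space of $d\times d$ matrices. For the Maxwell system, $\cF$ consists of all matrices $\diag(f,0)$ with a $3\times3$ block $f$. We say that $A_0$ satisfies the {\it visibility condition} if, for some $\omega$, the following holds at every $(x_0,\eta)$. If $f\in\cF$ and $fe\cdot\bar e'=0$ for the polarizations $e,e'$ at $t=0$ of all scattering pairs at $(x_0,\eta)$, then $f=0$.

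\section{Wave packets}

In this section and the next one, the symbols $O(\cdot)$ and $o(\cdot)$ refer to the joint limit
$$
h\to0,\qquad A\to A_0,\quad A'\to A_0\quad\mbox{in }C_b^\infty,
\eqno{(3.1)}
$$
uniformly in all other variables. No relation between the rates of convergence is assumed. Thus an $O$-estimate holds with one constant for all small $h$ and all $A,A'$ in some neighborhood of $A_0$; the neighborhood may depend on the estimate. To prove such an estimate, it suffices to show that every sequence of parameters obeying (3.1) has a subsequence along which it holds.

We use the standard semiclassical calculus \cite{Z}. By $\Op=\Op_h$ we denote the left quantization, and by $\WF$ the semiclassical wave front set of a sequence, taken at finite frequencies. For compactly supported symbols on $T^*\R^4$ the kernel is cut off near the diagonal. A function is {\it negligible} on a set if all its Sobolev norms there are $O(h^K)$ for every $K$.

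The next lemma is proved by the positive commutator method of H\"ormander, in the form used for symmetric systems by Ivrii \cite{I}. We include the proof because nothing is assumed about the characteristics of $A_j$.

\begin{Lemma}
Let $h=h_j\to0$, and let media $A_j$ converge to $A_0$ in $C^\infty_{\rm loc}$. Let $u_j$ be bounded in $L^2_{\rm loc}(\R^4)$ by a power of $h_j$, and put $f_j=L_{A_j}u_j$. Then all points of $\WF(u_j)\setminus\WF(f_j)$ are characteristic. A ray that does not meet $\WF(f_j)$ either lies in $\WF(u_j)$ or is disjoint from it.
\end{Lemma}

{\bf Proof.}
The formally self-adjoint operator ${\cal P}=-ihL_{A_j}$ has the symbol $P_j=\tau A_j+B(\xi)$, and $P_j\to P$. The first statement is therefore elliptic regularity.

For the second one we use Bony's theorem (\cite{H}, Section 8.5): a closed set is invariant under a smooth vector field if all its exterior conormals annihilate the field. So let $\rho_0\in\WF(u_j)\setminus\WF(f_j)$ be regular, and let $\varphi$ be a smooth real function such that $\varphi(\rho_0)=0$ and $\varphi\le0$ on $\WF(u_j)$ near $\rho_0$. We must show that $\{\tau+\lambda,\varphi\}(\rho_0)=0$. Suppose that this bracket is positive; for the other sign, replace $P_j$ by $-P_j$. After subtracting a quadratic function, we may assume that $\varphi\le-|\rho-\rho_0|^2$ on $\WF(u_j)$ near $\rho_0$.

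By (2.4), the matrix $\{P,\varphi\}(\rho_0)$ is positive definite on $\ker P(\rho_0)$. Hence, for some $C,c>0$ and all large $j$,
$$
\{P_j,\varphi\}+CP_j^2\ge cI
\eqno{(3.2)}
$$
on a small open ball $V\ni\rho_0$ disjoint from $\WF(f_j)$. Choose a real $\psi\in C_0^\infty(V)$ equal to 1 near $\rho_0$. Choose $\delta>0$ so that $\psi=1$ near $\WF(u_j)\cap V\cap\{\varphi\ge-\delta\}$, and put $W=V\cap\{\varphi>-\delta\}$.

Assume that $\|\Op(a)u_j\|=O(h^k)$ for all $a\in C_0^\infty(W)$. This is true for some $k$. Let $\gamma(r)=e^{-1/r}$ for $r>0$ and $\gamma(r)=0$ for $r\le0$, and put $g(r)=\int_0^r\gamma^2$. For $0<\delta'<\delta$, set
$$
Q=\Op(\psi^2g(\varphi+\delta')),\qquad G=\Op(\psi\gamma(\varphi+\delta')).
$$
Since these symbols are scalar,
$$
ih^{-1}[{\cal P},Q]=G^*\Op(\{P_j,\varphi\})G+R_0+hR_1.
$$
Here $R_0$ and $R_1$ have bounded symbols, the microsupport of $R_0$ misses $\WF(u_j)$, and that of $R_1$ is compact in $W$. Because $V$ misses $\WF(f_j)$, the quadratic form of the left-hand side on $u_j$ is $O(h^\infty)$, and $\|{\cal P}Gu_j\|=O(h^{k+1})$. Now (3.2) and the G{\aa}rding inequality give $\|Gu_j\|^2=O(h^{2k+1})$. As $\delta'<\delta$ is arbitrary, our assumption holds with $k+1/2$ in place of $k$. By induction $\rho_0\notin\WF(u_j)$, a contradiction. The lemma is proved.

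\bigskip

A {\it window} is a product $Y\times\Xi\subset\R^3_x\times\R^4_{\tau,\xi}$ of closed balls centered at a regular point. We require it to be so small that all its characteristic points are regular and belong to one eigenvalue $\lambda$. The {\it rays of the window} are those issuing from these points at $t=0$. A {\it profile} is a $\C^d$-valued Schwartz function $b$ on $\R^4$ whose Fourier transform is supported in $\Xi$.

Fix a real $\theta\in C_0^\infty(-1,1)$ equal to 1 near zero. For $y\in Y$, define the {\it packet}
$$
u^y(t)=\int_{-\infty}^{\infty}U_A(t-r)A^{-1}f^y(r)\,dr,\qquad
f^y(t,x)=h^{-1}\theta(t)\,b\Big(\frac th,\frac{x-y}h\Big).
\eqno{(3.3)}
$$
It solves $L_Au^y=0$ exactly. It equals $u^+-u^-$, where $u^+$ and $u^-$ are the retarded and advanced solutions with the source $f^y$. By unitarity, every finite energy solution of $L_Aw=0$ satisfies
$$
(w(t),u^y(0))_A=h^3\iint w(t+hs,y+hz)\cdot\theta(hs)\overline{b(s,z)}\,ds\,dz.
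\eqno{(3.4)}
$$

Put $v^y(s,z)=u^y(hs,y+hz)$, and define $v^\pm$ likewise. In the variables $(s,z)$ all derivatives of the coefficient are $O(h)$, so the solution group is bounded in each $H^k$ for times $|s|\le C/h$. For such $s$, Duhamel's formula gives
$$
\|\partial^\alpha v^\pm(s)\|_{L^2}=O(1),\qquad
\|\partial^\alpha v^\pm(s)\|_{L^2}=O((1+|s|)^{-K})\quad\mbox{if }\pm s\le0,
\eqno{(3.5)}
$$
for all $\alpha$ and $K$. The rescaled coefficient tends to the constant $A_0(y)$ locally uniformly, so the rescaled groups converge strongly. Together with (3.5), this shows that $v^y-v_0^y\to0$ in $C^\infty_{\rm loc}$, where
$$
v_0^y(s,z)=(2\pi)^{-3}\int e^{i(z\cdot\xi-s\lambda(y,\xi))}e(y,\xi)\,d\xi,
\eqno{(3.6)}
$$
$$
e(y,\xi)=\Pi(y,\xi)A_0(y)^{-1}\hat b(-\lambda(y,\xi),\xi),
$$
and $\Pi$ is the eigenprojection of $A_0^{-1}B$ belonging to $\lambda$.

We say that a sequence $u_j$ is {\it concentrated} on $\Gamma$ over an open subset of $\R^4$ if two conditions hold. First, $\WF(u_j)\subset\Gamma$ over this subset. Second, for every cutoff function $\psi$ supported there, $(1-\Op(a))\psi u_j$ is negligible for some $a\in C_0^\infty(\R^4_{\tau,\xi})$. Such a sequence is negligible near every point of the subset that is outside the projection of $\Gamma$.

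\begin{Lemma}
Let the rays of a window be defined on $[t_-,t_+]$, where $t_-<0<t_+$. Along any sequence obeying (3.1) with $y_j\to y$, the packets $u^{y_j}$ are concentrated, over a slightly larger open time interval, on the union $\Gamma_y$ of the rays of the window that issue from $y$.
\end{Lemma}

{\bf Proof.}
By compactness, the rays extend up to some time $t_*>t_+$. Let $\Gamma^+$ be the union of $\{(0,y)\}\times\Xi$, which contains the wave front set of the source, and $\Gamma_y\cap\{0\le t\le t_*\}$. By (3.5), $\WF(u^+)\subset\{t\ge0\}$.

A characteristic point close to $\Gamma^+$ is regular, and its ray can be followed back to a negative time. If the point has $t\le t_*$ and does not belong to $\Gamma^+$, this backward ray misses $\{(0,y)\}\times\Xi$. By Lemma 3.1, $\Gamma^+$ has a neighborhood in which $\WF(u^+)\cap\{t\le t_*\}\subset\Gamma^+$. Take a symbol $a$ compactly supported in this neighborhood and equal to 1 near $\Gamma^+$. Then
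$$
L_A(1-\Op(a))u^+=(1-\Op(a))f^{y_j}-[L_A,\Op(a)]u^+
$$
is negligible on $J\times\R^3$ for every compact interval $J\subset(-\infty,t_*)$. The function $(1-\Op(a))u^+$ is negligible at negative times. By the energy estimates, it is negligible on $J\times\R^3$.

The function $u^-$ is treated in the same way. Finally, $\WF(u^{y_j})$ has only characteristic points, since $L_Au^{y_j}=0$. The lemma is proved.

\bigskip

Consider now two windows $Y\times\Xi$ and $Y\times\Xi'$. Packets of the first are always built with the medium $A$. Packets $u'^y$ of the second are built with $A'$. We call the windows {\it $\ell$-separated} if their rays are defined for $|t|\le2\ell$ and the following holds: any two rays issuing from the same $y\in Y$, one from each window, have different velocities at $t=0$ and different positions for $0<|t|\le2\ell$. If the velocities at the two centers differ, this is true for small windows and small $\ell$.

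\begin{Lemma}
Let the windows be $\ell$-separated, and let $C$ be fixed. If $Z=(s,z)$ with $|s|\le2\ell/h$ and $|z|\le C/h$, and if $|W|,|W'|\le|Z|^{1/2}$, then
$$
|\partial^\alpha v^y(Z+W)|\,|\partial^{\alpha'}v'^y(Z+W')|=O((1+|Z|)^{-K})
\eqno{(3.7)}
$$
for all $\alpha,\alpha',K$.
\end{Lemma}

{\bf Proof.}
Both factors are bounded by (3.5). It therefore suffices to consider sequences for which $y_j\to y$, $|Z_j|\to\infty$, $Z_j/|Z_j|\to X_0$, and $r_j=h_j|Z_j|\to r$.

If $r>0$, the point $(0,y)+rX_0$ cannot lie on rays of both windows issuing from $y$. By Lemma 3.2, one of the packets is negligible near this point, and (3.7) follows.

If $r=0$, consider the functions $X\mapsto v^{y_j}(|Z_j|X)$ and $X\mapsto v'^{y_j}(|Z_j|X)$. They are packets centered at the origin, with the small parameter $1/|Z_j|$, for the media $A_j(y_j+r_jx)$ and $A'_j(y_j+r_jx)$. These media are bounded in $C_b^\infty$ and converge in $C^\infty_{\rm loc}$ to the constant $A_0(y)$. The cutoff $\theta(t)$ is replaced by $\theta(r_jt)$, but the bounds (3.5) remain available. So the proof of Lemma 3.2 applies with the background $A_0(y)$. Its rays are straight lines through the origin, and the two windows have no velocity in common. Hence one of the two functions is $O(|Z_j|^{-\infty})$, with all derivatives, near $X_0\ne0$. The lemma is proved.

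\bigskip

We finish with an inequality of Bessel type. It is stated in the Hilbert tensor product with $(u\otimes\bar u',w\otimes\bar w')=(u,w)_A\overline{(u',w')_{A'}}$.

\begin{Lemma}
Let the windows be $\ell$-separated, let $J$ be an interval of length at most $2\ell$, and let $g\in L^2(Y)$. Then
$$
X(g,J)=\int_J\int_Yg(y)\,u^y(t)\otimes\overline{u'^y(t)}\,dy\,dt
$$
satisfies $\|X(g,J)\|=O(h^5)\|g\|_{L^2}$.
\end{Lemma}

{\bf Proof.}
By unitarity,
$$
\|X(g,J)\|^2\le2\ell\int_{-2\ell}^{2\ell}\iint|g(y)g(x)|\,
|(u^y(t),u^x(0))_A|\,|(u'^y(t),u'^x(0))_{A'}|\,dx\,dy\,dt.
$$
Put $Z=(t,x-y)/h$ and express both scalar products by (3.4). Where both integration variables are at most $|Z|^{1/2}$ in size, use (3.7). Elsewhere use (3.5) and the decay of the profiles. The product of the two scalar products is thus $O(h^6(1+|Z|)^{-6})$. Integration in $t$ and Young's inequality supply a further factor $h^4$. The lemma is proved.

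\section{High frequency estimate}

\begin{Theorem}
Let $A_0$ satisfy the visibility condition. There exist $s,T,C>0$ and a $C_b^\infty$-neighborhood of $A_0$ such that
$$
\|F\|_{H^{-s}}\le C\big(\cD_T(A,A')+\|F\|_{H^{-s-1}}\big)
\eqno{(4.1)}
$$
whenever $A,A'$ belong to the neighborhood and $F=A'-A$ is $\cF$-valued and supported in $\bar D$.
\end{Theorem}

Symbols in this section are functions of $(x,\eta)\in T^*\R^3$. We write $\|F\|_{h,-k}=\|(1-h^2\Delta)^{-k/2}F\|_{L^2}$ for even $k>0$. Note that $\|F\|_{H^{-k}}\le\|F\|_{h,-k}$. The next lemma describes the information carried by one scattering pair.

\begin{Lemma}
Let a scattering pair at $(x_0,\eta_0)$ be given, with $\omega(x_0,\eta_0)=1$ and polarizations $e_0,e_0'$, and let $\delta>0$. There exist numbers $m_0<1$, $T$, $C_0$, a ball $Y$ centered at $x_0$, and a smooth symbol $\sigma$ on $Y\times\R^3$ with the following properties. The symbol is compactly supported in $\eta$, its values are linear forms on matrices, and
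$$
|\sigma(x_0,\eta_0)f-fe_0\cdot\bar e_0'|\le\delta|f|.
\eqno{(4.2)}
$$
Let $q$ be any scalar symbol that is bounded with all derivatives, vanishes for large $|\eta|$, and equals 1 for $\omega\le m_0$. Then, for every $k$ and for $F=A'-A$ supported in $\bar D$,
$$
\|\Op(\sigma)F\|_{L^2(Y)}\le C_0\|\Op(q)F\|_{L^2}+O(h^{-1})\cD_T+o(1)\|F\|_{h,-k}.
\eqno{(4.3)}
$$
\end{Lemma}

It is essential that $C_0$ does not depend on $k$. We first derive the theorem from the lemma.

\bigskip

{\bf Proof of Theorem 4.1.}
At every point of the compact set $\{x\in\bar D,\ \omega=1\}$, the visibility condition gives finitely many forms $fe_0\cdot\bar e_0'$ with no common nonzero root in $\cF$. If $\delta$ is small, the corresponding symbols $\sigma$ have the same property near that point. We choose a finite covering by such neighborhoods and obtain finitely many symbols $\sigma_\nu$ and balls $Y_\nu$. Let $T$ be the largest of the associated times.

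Take $m<1$ greater than all the numbers $m_0$, and take $\psi\in C_0^\infty(\R^3)$ equal to 1 near $\bar D$. We can do this so that the set $\{x\in\operatorname{supp}\psi,\ m\le\omega\le1/m\}$ is still covered. Let $a\in C^\infty(\R)$ equal 1 on $(-\infty,1]$ and 0 on $[1/m,\infty)$. Put
$$
N(h)=\|\Op_h(a(\omega))F\|_{L^2},\qquad q=a(\omega/m).
$$
Then $q=1$ for $\omega\le m$, and $\|\Op_h(q)F\|_{L^2}=N(h/m)$. The function $a(\omega)-q$ is supported in $\{m\le\omega\le1/m\}$. By a partition of unity,
$$
\psi\,(a(\omega)-q)\,{\rm Id}_{\cF}=\sum_\nu r_\nu\sigma_\nu
$$
with $\cF$-valued symbols $r_\nu$ compactly supported in ${\rm int}\,Y_\nu\times\R^3$. Since $F$ is supported in $\bar D$, omitting the factor $\psi$ costs $O(h^\infty)\|F\|_{h,-k}$. The composition formula and (4.3) now give
$$
N(h)\le C_1N(h/m)+O(h^{-1})\cD_T+o(1)\|F\|_{h,-k},
\eqno{(4.4)}
$$
where $C_1$ is independent of $k$.

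Choose $s>1$ with $C_1m^s\le1/2$, and then choose $k>s$. Let $[\,\cdot\,]$ be the norm of $L^2((0,h_0),h^{2s-1}dh)$, where $h_0\le m$. A change of variable and Plancherel's theorem give
$$
[N(\cdot/m)]\le m^s[N]+C(h_0)\|F\|_{H^{-s-1}},\qquad
\big[\,\|F\|_{h,-k}\big]\le C_2\|F\|_{H^{-s}},
$$
with $C_2$ independent of $h_0$. The number $[N]$ is finite because $F\in L^2$. Hence, for any $\delta_1>0$, (4.4) implies
$$
[N]\le C\big(\cD_T+\|F\|_{H^{-s-1}}\big)+\delta_1\|F\|_{H^{-s}},
\eqno{(4.5)}
$$
provided that $h_0$ and the neighborhood of $A_0$ are small enough.

For a lower bound, take $a_0\in C_0^\infty(\R^3_\eta)$ equal to 1 near zero and supported where $\sup_x\omega(x,\eta)<1$. Then $\|\Op(a_0)F\|_{L^2}\le CN(h)+O(h)\|F\|_{h,-k}$. Moreover,
$$
\int_0^{h_0}|a_0(h\eta)|^2h^{2s-1}dh\ge c|\eta|^{-2s}\quad\mbox{for}\quad|\eta|\ge1/h_0,
$$
with $c>0$ independent of $h_0$. Therefore
$$
\|F\|_{H^{-s}}\le C_3[N]+C_3h_0\|F\|_{H^{-s}}+C(h_0)\|F\|_{H^{-s-1}},
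$$
where $C_3$ is independent of $h_0$. For small $\delta_1$ and $h_0$, this inequality and (4.5) yield (4.1). The theorem is proved.

\bigskip

{\bf Proof of Lemma 4.2.}
We first choose the windows. By (iii), the two rays meet at finitely many times $t_0=0,t_1,\dots,t_R$. After shortening the interval slightly, we may assume that none of them is an endpoint. For each $i$, choose $\ell$-separated windows $Y_i\times\Xi_i$ and $Y_i\times\Xi_i'$ centered at the points of the two rays at time $t_i$. By (iv), we can arrange that, for some $m_0<1$,
$$
\omega(x,\xi'-\xi)<m_0\quad\mbox{on}\quad Y_i\times\Xi_i\times\Xi_i'\qquad(i\ge1).
\eqno{(4.6)}
$$
Decrease $\ell$ so that the intervals $J_i=[t_i-\ell,t_i+\ell]$ are disjoint and lie in $(t_-+\ell,t_+-\ell)$, and so that the following two properties hold.

(a) For $i\ge1$ and $t\in J_i$, the two rays stay in the interiors of the $i$-th windows shrunk by the factor $1/2$.

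(b) The first ray for $t\le t_-+\ell$, and the second ray for $t\ge t_+-\ell$, avoid the support of a function $\psi_D\in C_0^\infty(\Omega)$ equal to 1 near $\bar D$.

Now shrink the windows with $i=0$ to $Y\times\Xi$ and $Y\times\Xi'$. If these are small enough, all their rays are defined on $[t_-,t_+]$ and satisfy (a) and (b). Also, a ray of the first can meet a ray of the second only when $|t-t_i|<\ell/3$ for some $i$. Let $u^y,u'^y$ be the packets with the profiles
$$
\hat b=\beta A_0(x_0)e_0,\qquad\hat b'=\beta'A_0(x_0)e_0',
$$
where $\beta,\beta'\ge0$ are smooth, supported in $\Xi,\Xi'$, and positive at the centers.

Let $I_i=[t_i-2\ell/3,t_i+2\ell/3]$ and $I_*=[-\ell/3,\ell/3]$. The function $\mu_i=\frac3{2\ell}1_{I_i}*1_{I_*}$ is supported in $J_i$ and equals 1 for $|t-t_i|\le\ell/3$. For a matrix function $G$, define
$$
S_iG(y)=h^{-4}\int\mu_i(t)\,(Gu^y(t),u'^y(t))\,dt\qquad(y\in Y).
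$$
Estimate (4.3) follows from the three statements
$$
\sum_{i=0}^RS_iF(y)=O(h^{-1})\cD_T+O(h^\infty)\|F\|_{H^{-k}},
\eqno{(4.7)}
$$
$$
\|S_0F-\Op(\sigma)F\|_{L^2(Y)}=o(1)\|F\|_{h,-k},
\eqno{(4.8)}
$$
$$
\|S_iF\|_{L^2(Y)}\le C\|\Op(q)F\|_{L^2}+O(h^\infty)\|F\|_{H^{-k}}\qquad(i\ge1),
\eqno{(4.9)}
$$
where $C$ is independent of $q$ and $k$. We prove them in turn.

To prove (4.7), take smooth functions $\varphi_\pm(t)$ as follows. The function $\varphi_-$ vanishes near $(-\infty,t_-]$ and equals 1 for $t\ge t_-+\ell$. The function $\varphi_+$ vanishes near $[t_+,\infty)$ and equals 1 for $t\le t_+-\ell$. Since $\tau\ne0$ on $\Xi$, we have $b=\partial_s\tilde b$ for another profile $\tilde b$. Its packet $\tilde u^y$ satisfies $h\partial_t\tilde u^y=u^y$ up to a negligible term coming from $\theta'$. We have
$$
L_A(\varphi_-\psi_D\tilde u^y)=\varphi_-B(\nabla\psi_D)\tilde u^y+\dot\varphi_-\psi_DA\tilde u^y.
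$$
The last term is negligible by (b) and Lemma 3.2. Let $f$ be the first term on the right, cut off smoothly in $t_+<t<t_++1$. It is supported in $\R\times{\cal O}$, and $\|f\|_{H^1}=O(h^{1/2})$ by (3.5). By the energy estimates, the solution $w$ in (2.3) differs negligibly from $\varphi_-\psi_D\tilde u^y$ on $[t_-,t_+]$.

In the same way, the source $f'=\varphi_+B(\nabla\psi_D)u'^y$ has $L^2$-norm $O(h^{3/2})$ on this time interval, and $w'$ differs negligibly from $\varphi_+\psi_Du'^y$. With $T=t_+-t_-+1$, inequality (2.3) gives
$$
\int\varphi_-\varphi_+\,(Fu^y,u'^y)\,dt=O(h^3)\cD_T+O(h^\infty)\|F\|_{H^{-k}}.
$$
The rays of the two windows do not meet on the support of $\varphi_-\varphi_+-\sum\mu_i$. For these times the product of the packets is negligible near $\bar D$, by Lemma 3.2. This proves (4.7).

To prove (4.8), let $\psi_*\in C_0^\infty(\R^3)$ equal 1 near $\bar D$ and near all the $Y_i$. Then $S_0F(y)=\int M(y,z)F(y+hz)\,dz$, where
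$$
M(y,z)f=\psi_*(y+hz)\int\mu_0(hs)\,fv^y(s,z)\cdot\overline{v'^y(s,z)}\,ds.
$$
By Lemma 3.3 and dominated convergence, $M(y,\cdot)$ tends in the Schwartz topology, uniformly in $y$, to the kernel $M_0(y,z)f=\int fv_0^y\cdot\overline{v_0'^y}\,ds$. Put $\sigma(y,\eta)=\int e^{iz\cdot\eta}M_0(y,z)\,dz$. The operator defined by $M_0$ is then $\Op(\sigma)$. In the operator defined by $M-M_0$, we write $F=(1-h^2\Delta)^{k/2}G$, integrate by parts, and apply Young's inequality. This gives (4.8).

Formula (3.6) yields
$$
\sigma(y,\eta)f=(2\pi)^{-2}\int fe(y,\xi)\cdot\overline{e'(y,\xi+\eta)}\;
\delta_0\big(\lambda(y,\xi)-\lambda'(y,\xi+\eta)\big)\,d\xi,
$$
where $\delta_0$ is the Dirac function. Its argument has nonzero $\xi$-gradient on the support of the integrand, because the velocities differ. So $\sigma$ is smooth and compactly supported in $\eta$. At $(x_0,\eta_0)$, the right-hand side is the integral of $f\Pi e_0\cdot\overline{\Pi'e_0'}$ against a nonzero positive measure. We normalize $\beta$ so that this measure has mass one. For small windows, $\Pi e_0$ and $\Pi'e_0'$ are close to $e_0$ and $e_0'$, and (4.2) follows.

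It remains to prove (4.9). Fix $i\ge1$, and take $\psi_i\in C_0^\infty({\rm int}\,Y_i)$ equal to 1 near the ball of half the radius. Let $t\in J_i$. By (a) and Lemma 3.2, the products of components $\overline{u^y_\alpha(t)}\,u'^y_{\alpha'}(t)$ are concentrated at points $(x,\xi'-\xi)$ near which $\psi_iq=1$; here we use (4.6). Therefore
$$
S_iF=S_i(\psi_i\Op(q)F)+O(h^\infty)\|F\|_{H^{-k}}.
$$
So it is enough to show that $S_i:L^2(Y_i)\to L^2(Y)$ has norm $O(1)$.

For $x\in Y_i$ and $1\le\alpha\le d$, let $u^{x,\alpha}$ be a packet of the window $Y_i\times\Xi_i$. As the Fourier transform of its profile, we take the $\alpha$-th basis vector times a real function equal to 1 near the ball of half the radius of $\Xi_i$. Define $u'^{x,\alpha'}$ similarly. For this profile, the integral in (3.4) applies to the $\alpha$-th component of $w$ a Fourier multiplier equal to 1 on the frequencies of $u^y$ near $J_i$. Hence
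$$
u^y_\alpha(t,x)=h^{-3}(u^y(t),u^{x,\alpha}(0))_A+O(h^\infty)\qquad(t\in J_i,\ x\in Y_i),
$$
and the same holds for $u'^y$. Let $X^{\alpha\alpha'}$ denote the expression of Lemma 3.4 built from the new packets. For $g\in L^2(Y)$ and $G\in L^2(Y_i)$, unitarity and the definition of $\mu_i$ give
$$
\int_Yg\,S_iG\,dy=\frac{3}{2\ell}\,h^{-10}\sum_{\alpha,\alpha'}
\big(X(g,I_i),X^{\alpha\alpha'}(\overline{G_{\alpha'\alpha}},I_*)\big)+O(h^\infty)\|g\|\,\|G\|.
$$
By Lemma 3.4, the right-hand side is $O(1)\|g\|\,\|G\|$. This proves (4.9) and the lemma.

\section{Visibility for the Maxwell system}

\begin{Theorem}
The medium $A_0=\diag(\varepsilon_0,I)$ satisfies the visibility condition in each of the following cases:

{\rm(A)} $\varepsilon_0=n^2I$, where $n\in C_b^\infty$, $\inf n>0$, and no geodesic of the metric (1.3) stays in $\bar D$ for all $t\ge0$;

{\rm(B)} $\varepsilon_0$ is a constant positive definite Hermitian matrix.
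\end{Theorem}

{\bf Proof.}
Fix $x_0\in\bar D$ and $\eta\ne0$. Let $\nu$ be one of the two unit vectors parallel to $\eta$, and let $p\in\nu^\bot$ be small and real. The matrix $A_0(x_0)-B(p)$ is positive definite. A vector $e\neq0$ is a polarization at $\tau=-1$, $\xi=p+q\nu$ exactly when
$$
(A_0(x_0)-B(p))^{-1}B(\nu)e=q^{-1}e.
\eqno{(5.1)}
$$
The operator in (5.1) is diagonalizable, has real spectrum, and has rank independent of $p$. Hence its positive and negative spectral subspaces $V_\pm(p)$ depend continuously on $p$. Let $f\in\cF$ annihilate the polarizations of all scattering pairs at $(x_0,\eta)$. We claim that, for a suitable choice of $\nu$,
$$
fe\cdot\bar e'=0\quad\mbox{for}\quad e\in V_-(p),\ e'\in V_+(p),\ \mbox{and all small }p.
\eqno{(5.2)}
$$

Let first $A_0$ be constant; this part of the argument applies to any system (2.1). For an open dense set of $p$, the eigenvalues in (5.1) have locally constant multiplicities. By homogeneity, the corresponding characteristic points are regular. By (2.4) and (5.1), $\nu\cdot\partial_\xi\lambda$ has the sign of $q$. So two roots $q<0<q'$ give straight rays with different nonzero velocities. These rays leave $\bar D$ and meet only at $t=0$, so they form a scattering pair at $(x_0,(q'-q)\nu)$. This proves (5.2) for a dense set of $p$, and then for all small $p$ by continuity.

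In case (A), take $\omega=|\eta|/n$. All characteristic points with $\tau\ne0$ are regular, and the rays project to unit speed geodesics of (1.3). Let $\gamma$ be the geodesic issuing from $x_0$ in the direction $\nu$. Let $[a_-,a_+]\ni0$ be the maximal interval on which $\gamma$ stays in $\bar D$. Choose the sign of $\nu$ so that $a_+\le-a_-$. If $\gamma$ is periodic in $\R^3$, its least period exceeds $a_+-a_-\ge2a_+$, since $\gamma$ leaves $\bar D$. So there is $t_+>a_+$ such that $\gamma(t_+)\notin\bar D$ and $\gamma$ has no period in $(0,2t_+]$.

For $p=0$ the two rays are $x(t)=\gamma(-t)$ and $x'(t)=\gamma(t)$, $|t|\le t_+$. Their covectors have $\omega$-length one, and $\omega(x_0,\xi'(0)-\xi(0))=2$. Suppose that they meet at some $t\ne0$. The velocities there are not equal, for otherwise the rays would coincide. They are not opposite either, for otherwise $\gamma$ would have the period $2|t|$. Hence $\omega(x(t),\xi'(t)-\xi(t))<2$, and we have a scattering pair. Conditions (ii)--(iv) persist under small perturbations of the initial covectors. So the rays with the initial covectors $p\mp(n(x_0)^2-|p|^2)^{1/2}\nu$ also form a scattering pair for small $p$. This proves (5.2).

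It remains to deduce $f=0$ from (5.2). We write $f$ also for its $3\times3$ block. Put $\varphi(E)=\varepsilon_0(x_0)E\cdot\nu$ and ${\cal E}=\ker\varphi$. A polarization $(E,H)$ satisfies $\varepsilon_0E=-\xi\times H$. Therefore
$$
\varphi(E)=-(p\times H)\cdot\nu\quad\mbox{on}\quad V_\pm(p).
\eqno{(5.3)}
$$
For $p=0$, the sum $V_+\oplus V_-$ is the range of the operator in (5.1), namely ${\cal E}\times\nu^\bot_{\C}$. The map $(E,H)\mapsto(E,-H)$ interchanges the summands. It follows that $V_\pm(0)=\{(E,\pm ZE):E\in{\cal E}\}$ for an isomorphism $Z:{\cal E}\to\nu_\C^\bot$. By (5.2), $f$ vanishes on ${\cal E}\times{\cal E}$. Thus
$$
fE\cdot\bar E'=\varphi(E)\overline{g(E')}+g'(E)\overline{\varphi(E')}
$$
for some linear forms $g,g'$.

Put $p=rp_0$ in (5.2), divide by $r$, and let $r\to0$. By (5.3) and the continuity of $V_\pm$, we get
$$
l(E)\overline{g(E')}=g'(E)\overline{l(E')}\quad(E,E'\in{\cal E}),\qquad l(E)=(p_0\times ZE)\cdot\nu.
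$$
So $g$ and $g'$ vanish on the line $\ker l\subset{\cal E}$. Two independent vectors $p_0$ give two different lines, and hence $g$ and $g'$ vanish on ${\cal E}$. Then $fE\cdot\bar E'=c\,\varphi(E)\overline{\varphi(E')}$. Dividing (5.2) by $r^2$, we find $c\,l(E)\overline{l(E')}=0$, so $c=0$. The theorem is proved.

\section{Linear problem}

Let $F$ be an $\cF$-valued distribution supported in $\bar D$. The expression $(Fu,u')$ makes sense for $u,u'$ smooth near $\bar D$. We call $F$ {\it invisible} if
$$
\int_{-\infty}^\infty(F\partial_tw,w')\,dt=0
\eqno{(6.1)}
$$
for every retarded solution $w$ and every advanced solution $w'$ in the medium $A_0$ with sources in $C_0^\infty(\R\times{\cal O})$. The invisible distributions form the kernel of the linearized problem.

\begin{Theorem}
Every invisible distribution is zero in each of the following cases:

{\rm(1)} $A_0$ is constant and satisfies the visibility condition;

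{\rm(2)} $A_0=\diag(n^2I,I)$ is any isotropic medium for the Maxwell system.
\end{Theorem}

{\bf Proof.}
The resolvent $R(\kappa)=(\kappa A_0+B(\partial))^{-1}$ is holomorphic in $L^2$ for ${\rm Re}\,\kappa\ne0$. In (6.1), take the sources $a(t)g(x)$ and $a(t)g'(x)$, where $g,g'\in C_0^\infty({\cal O})$ and $a\ge0$ is a nonzero test function. Replace $w(t)$ by $w(t+r)$, multiply by $e^{-\kappa r}$, and integrate in $r$. For large real $\kappa$ the integrals converge by the energy estimates, and we obtain
$$
(FR(\kappa)g,R(-\kappa)g')=0.
\eqno{(6.2)}
$$
If $u$ is a smooth solution of $(\kappa A_0+B(\partial))u=0$ near $\bar D$, then $\psi u=R(\kappa)(B(\nabla\psi)u)$ for a suitable $\psi\in C_0^\infty(\Omega)$ equal to 1 near $\bar D$. Therefore (6.2) implies
$$
(Fu,u')=0\quad\mbox{if}\quad(\kappa A_0+B(\partial))u=(-\kappa A_0+B(\partial))u'=0\ \mbox{ near }\bar D.
\eqno{(6.3)}
$$

In case (1), take a scattering pair at $(x_0,\eta)$ and put $u=\exp(\kappa\xi\cdot x/\tau)e$ and $u'=\exp(-\kappa\xi'\cdot x/\tau)e'$. Then (6.3) reads $\langle Fe\cdot\bar e',\exp(-\kappa\eta\cdot x/\tau)\rangle=0$. The left-hand side is entire in $\kappa$, and $\kappa=i\tau$ gives $\hat F(\eta)e\cdot\bar e'=0$. By visibility, $\hat F(\eta)=0$ for all $\eta\ne0$.

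In case (2), the electric parts of $u$ and $u'$ in (6.3) are arbitrary solutions of
$$
\curl\curl E+\kappa^2n^2E=0,\qquad\dv(n^2E)=0.
\eqno{(6.4)}
$$
These equations imply the elliptic system $\Delta E+\nabla(E\cdot\nabla\ln n^2)=\kappa^2n^2E$. So $R(\kappa)g$, restricted to a neighborhood of $\bar D$ on which $g=0$, is holomorphic with values in $C^\infty$. Hence (6.2) and (6.3) hold for all $\kappa>0$.

Next we pass to $\kappa=0$. Let ${\cal B}$ be an open ball containing $\bar D$, and let $E\in C^\infty(\bar{\cal B})$ solve (6.4) with $\kappa=0$. By the Lax--Milgram lemma, there is $G\in H_0(\curl,{\cal B})$ with $\curl\curl G+\kappa^2n^2G=-\kappa^2n^2E$. It satisfies $\dv(n^2G)=0$. For such fields the Friedrichs inequality $\|G\|\le C\|\curl G\|$ holds (\cite{M}, Chapter 4), whence $\|G\|_{L^2}=O(\kappa^2)$. Thus $E+G$ solves (6.4), and by ellipticity it tends to $E$ in $C^\infty({\cal B})$. The solution space of (6.4) is invariant under conjugation. The theorem is therefore a consequence of the following lemma.

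\begin{Lemma}
Let $F$ be a $3\times3$ matrix of distributions compactly supported in ${\cal B}$. Suppose that
$$
\sum_{j,k}\langle F_{jk},E_kE'_j\rangle=0
\eqno{(6.5)}
$$
for all $E,E'\in C^\infty(\bar{\cal B})$ solving $\curl\curl E=0$, $\dv(n^2E)=0$. Then $F=0$.
\end{Lemma}

{\bf Proof.}
We use two kinds of solutions. The first kind is $\nabla u$, where $\dv(n^2\nabla u)=0$. For the second kind, let $v$ be harmonic. By the Poincar\'e lemma, there is a field $E_v$ with $\curl E_v=\nabla v$. After adding the gradient of a solution of a Dirichlet problem, we also have $\dv(n^2E_v)=0$.

Let $\xi\in\R^3\setminus0$, and let $\alpha=\alpha_1+i\alpha_2$, where $\alpha_1,\alpha_2\in\xi^\bot$ are orthonormal. For large $r$, put
$$
\zeta_\pm=-i\xi/2\pm\big(r\alpha_1+i\sqrt{r^2-|\xi|^2/4}\,\alpha_2\big).
$$
Then $\zeta_\pm\cdot\zeta_\pm=0$, $\zeta_+\cdot\zeta_-=-|\xi|^2/2$, and $\zeta_\pm/r\to\pm\alpha$. We use Calder\'on's harmonic functions $v_\pm$ and the solutions $u_\pm$ of $\dv(n^2\nabla u)=0$ constructed by Sylvester and Uhlmann \cite{SyU}:
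$$
v_\pm=e^{\zeta_\pm\cdot x},\qquad u_\pm=n^{-1}e^{\zeta_\pm\cdot x}(1+\rho_\pm),\qquad
\|\rho_\pm\|_{C^k(\bar{\cal B})}=O(1/r).
\eqno{(6.6)}
$$
Here $k$ can be any prescribed number. All limits below are taken as $r\to\infty$.

All distributions below are compactly supported in ${\cal B}$. We use two elementary facts about them.

(F1) If $a>0$ is smooth and $\dv(a\nabla p)=0$, then $p=0$. Indeed, $p$ is smooth and $\int a|\nabla p|^2=0$.

(F2) If $\hat W(\xi)\cdot\alpha=0$ for all $\xi,\alpha$ as above, then $\curl W=0$. A field with $\curl W=0$ is the gradient of a distribution compactly supported in ${\cal B}$.

Since $E$ and $E'$ can be interchanged, the symmetric and skew-symmetric parts of $F$ satisfy (6.5) separately.

Let $F$ be symmetric, and put $G=F/n^2$. We insert $\nabla u_+$ and $\nabla u_-$ into (6.5) and divide by $r^2$. In the limit,
$$
\hat G(\xi)\alpha\cdot\alpha=0.
\eqno{(6.7)}
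$$
We now use holomorphic dependence on $\alpha$, in the spirit of Eskin \cite{E}. Let ${\cal N}$ be the cone of nonzero $\alpha\in\C^3$ with $\alpha\cdot\alpha=0$. Near a real $\xi\ne0$, the two lines of ${\cal N}$ orthogonal to $\xi$ depend holomorphically on $\xi$. So (6.7) holds on an open subset of the connected complex hypersurface $\{\xi\cdot\alpha=0\}\subset\C^3\times{\cal N}$, and hence on all of it. The quotient $\hat G(\xi)\alpha\cdot\alpha/(\xi\cdot\alpha)$ is thus holomorphic on $\C^3\times{\cal N}$ and homogeneous of degree one in $\alpha$.

Under the substitution $\alpha=(z_1^2-z_2^2,\,i(z_1^2+z_2^2),\,2z_1z_2)$, the quotient becomes a holomorphic function of $z\in\C^2\setminus0$ that is homogeneous of degree two. Such a function is a quadratic polynomial. So the quotient is linear in $\alpha$, and we write it as $2i\hat V(\xi)\cdot\alpha$. If the Fourier transform of a compactly supported distribution, divided by a polynomial, is entire, then it is the Fourier transform of a distribution with the same convex hull of support (\cite{H}, Theorem 7.3.2). Since ${\cal N}$ spans $\C^3$, the vector $V$ is a distribution compactly supported in ${\cal B}$. The quadratic form of $G_{jk}-\partial_jV_k-\partial_kV_j$ vanishes on ${\cal N}$, so this matrix is scalar. With $W=n^2V$, we can therefore write
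$$
F_{jk}=n^2(\partial_jV_k+\partial_kV_j)-(\dv W)\delta_{jk}+n^2\varphi\,\delta_{jk}
$$
for a scalar distribution $\varphi$. Insert this into (6.5) and integrate by parts. Using $\dv(n^2E)=\dv(n^2E')=0$ and
$$
\nabla(E\cdot E')=(E\cdot\nabla)E'+(E'\cdot\nabla)E+E\times\curl E'+E'\times\curl E,
$$
we obtain
$$
\langle\varphi,n^2E\cdot E'\rangle+\langle W,E\times\curl E'+E'\times\curl E\rangle=0.
\eqno{(6.8)}
$$

We use (6.8) three times. First take the fields $\nabla u_+$ and $\nabla u_-$. Since $2n^2\nabla u_+\cdot\nabla u_-=\dv(n^2\nabla(u_+u_-))$, we get $\langle\dv(n^2\nabla\varphi),u_+u_-\rangle=0$. In the limit $\dv(n^2\nabla\varphi)=0$, so $\varphi=0$ by (F1).

Next take $E_{v_+}$ and $\nabla u_-$. This gives $\langle\curl W,v_+\nabla u_-\rangle=0$, and $v_+\nabla u_-/r\to-\alpha n^{-1}e^{-i\xi\cdot x}$. By (F2), $\curl W=n\nabla p$ for some $p$. Then $\dv(n\nabla p)=0$, so $p=0$ and $W=\nabla\psi$.

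Finally take $E_{v_+}$ and $E_{v_-}$. Since $\dv(E\times\curl E')=\curl E\cdot\curl E'$, we get $\langle\psi,\nabla v_+\cdot\nabla v_-\rangle=0$. This says that $|\xi|^2\hat\psi(\xi)=0$. Thus $W=0$ and $F=0$.

Now let $F$ be skew-symmetric. Then (6.5) takes the form $\langle W,E\times E'\rangle=0$, where $W$ is now the axial vector of $F$. The fields $\nabla u_\pm$ give $\langle\curl W,u_+\nabla u_-\rangle=0$. As before, $\curl W=n^2\nabla p$ with $p=0$, so $W=\nabla\psi$. At this stage $F$ has the form of the potential fields of \cite{NS}, for the Euclidean metric.

The fields $E_{v_+}$ and $\nabla u_-$ give
$$
\langle\psi,\nabla v_+\cdot\nabla u_-\rangle=0.
\eqno{(6.9)}
$$
Here $\nabla v_+\cdot\nabla u_-/r\to e^{-i\xi\cdot x}\alpha\cdot\nabla(1/n)$. By (F2), $\psi\nabla(1/n)=\nabla\varphi$ for some $\varphi$. Put $\tilde u=nu_-$ and
$$
{\cal L}=\Delta-n^{-1}(\Delta n)=n^{-1}\dv\big(n^2\nabla(n^{-1}\,\cdot\,)\big).
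$$
Then ${\cal L}\tilde u=0$, so $2\nabla v_+\cdot\nabla\tilde u={\cal L}(v_+\tilde u)$. Equation (6.9) becomes
$$
0=\langle\psi/n,\nabla v_+\cdot\nabla\tilde u\rangle+\langle\nabla\varphi,\tilde u\nabla v_+\rangle
=\tfrac12\langle{\cal L}(\psi/n-\varphi),v_+\tilde u\rangle.
$$
In the limit ${\cal L}(\psi/n-\varphi)=0$, and (F1) gives $\psi=n\varphi$. Consequently $W=\nabla\psi=\varphi\nabla n+n\psi\nabla(1/n)=0$. This proves the lemma and Theorem 6.1.

\section{Nonlinear problem}

We can now prove the main result.

\begin{Theorem}
Let $D\subset\R^3$ be a bounded domain, and let $\Omega$ be a bounded open set containing $\bar D$. Let $\varepsilon_0$ be a non-trapping isotropic tensor or a constant tensor, as in cases {\rm(A)} and {\rm(B)} of Theorem 5.1. There exist positive numbers $N,\delta,T,s,C$ with the following property. Let Hermitian tensor fields $\varepsilon_1,\varepsilon_2\in C_b^\infty$ coincide outside $D$ and satisfy
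$$
\|\varepsilon_i-\varepsilon_0\|_{C^N(\R^3)}<\delta\qquad(i=1,2).
\eqno{(7.1)}
$$
Let $\cD_T$ be the distance between their data for the Maxwell system. Then
$$
\|\varepsilon_2-\varepsilon_1\|_{H^{-s}}\le C\,\cD_T.
\eqno{(7.2)}
$$
In particular, equal data imply $\varepsilon_1=\varepsilon_2$. For any prescribed $\mu\in(0,1)$, the numbers can be chosen so that also
$$
\|\varepsilon_2-\varepsilon_1\|_{L^\infty}\le C\,\cD_T^{\,\mu}.
\eqno{(7.3)}
$$
\end{Theorem}

{\bf Proof.}
By Theorem 5.1, Theorem 4.1 applies to $A_0=\diag(\varepsilon_0,I)$. Let $s$ be the number it provides. Suppose that (7.2) fails for every choice of $N,\delta,T,C$. Then there are media $A_j,A_j'\to A_0$ in $C_b^\infty$ such that $F_j=A_j'-A_j$ is $\cF$-valued, is supported in $\bar D$, and satisfies
$$
\|F_j\|_{H^{-s}}>j\,\cD_j(A_j,A_j').
\eqno{(7.4)}
$$
By Rellich's theorem, a subsequence of $F_j/\|F_j\|_{H^{-s}}$ converges in $H^{-s-1}$ to an $\cF$-valued distribution $F$ supported in $\bar D$. Inequalities (4.1) and (7.4) show that $F\ne0$.

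Fix sources $f,f'\in C_0^\infty(\R\times{\cal O})$ and an interval $(t_-,t_+)$ containing their time supports. By the energy estimates, the solutions $w_j,w_j'$ in the media $A_j,A_j'$ converge on this interval, in every Sobolev norm, to the solutions $w,w'$ in the medium $A_0$. Apply (2.3) with $T=j$, divide by $\|F_j\|_{H^{-s}}$, and let $j\to\infty$. By (7.4), the limit is (6.1). Thus $F$ is invisible, and $F=0$ by Theorem 6.1. This contradiction proves (7.2).

Finally, if $N$ is large enough, then
$$
\|G\|_{L^\infty}\le C\|G\|_{H^2}\le C\|G\|_{H^{-s}}^\mu\|G\|_{H^N}^{1-\mu}.
$$
For $G=\varepsilon_2-\varepsilon_1$, the last factor is bounded by (7.1). This gives (7.3), and the theorem is proved.

\bigskip

The theorem applies, in particular, to the tensors (1.2) on a non-trapping background. The field $\chi$ may range over any $C^N$-bounded set of smooth Hermitian fields with prescribed values outside $D$, provided that $k$ is fixed and large. A potential field of \cite{NS} supported in $D$ is then distinguished from $\chi=0$, although the two have the same polarization data in the limit $k\to\infty$.

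\section{Elastic waves}

The proof of Theorem 7.1 used only the visibility condition and the absence of invisible distributions. By Theorem 6.1, it therefore works near every constant medium of a system (2.1) that satisfies the visibility condition. We apply this remark to the equations of elasticity,
$$
\varrho\,\partial_tv=\dv\Sigma,\qquad{\bf C}^{-1}\partial_t\Sigma=\nabla\odot v.
\eqno{(8.1)}
$$
Here $v$ is the velocity, $\Sigma$ is the stress, $\varrho>0$ is the density, and $a\odot b=(a\otimes b+b\otimes a)/2$. The stiffness tensor ${\bf C}$ is a positive definite symmetric operator on real symmetric matrices. System (8.1) has the form (2.1) with $d=9$ and $A=\diag(\varrho I,{\bf C}^{-1})$. Anisotropic perturbations of a homogeneous isotropic body were recently studied by linearization in \cite{LMOSZ}. The computation below is of the same nature as the linearized problem there; the nonlinear conclusion for two unknown media comes from Theorem 4.1.

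\begin{Theorem}
Let $(\varrho_0,{\bf C}_0)$ be constant and isotropic. Then Theorem 7.1 holds for system (8.1), with the pairs $(\varrho_i,{\bf C}_i)$ in place of $\varepsilon_i$. No material symmetry of ${\bf C}_1$ or ${\bf C}_2$ is required.
\end{Theorem}

{\bf Proof.}
Let $\cF$ consist of the operators $f=\diag(rI,S)$, where $r\in\C$ and $S$ is complex symmetric. As in Section 5, it suffices to show that (5.2) implies $f=0$. The resulting estimates for ${\bf C}_2^{-1}-{\bf C}_1^{-1}$ pass to ${\bf C}_2-{\bf C}_1$ when $N$ is large.

A polarization at $\tau=-1$ has the form $(v,-{\bf C}_0(\xi\odot v))$. We represent it by the pair $(v,\xi\odot v)$. In these terms $f$ is the bilinear form
$$
Q\big((v,e),(v',e')\big)=r\,v\cdot v'+c(e,e'),
$$
where $c$ is the symmetric form of the operator ${\bf C}_0S{\bf C}_0$. Let $0<a<b$ be the squared slownesses of pressure and shear waves. Put $q_1=(a-|p|^2)^{1/2}$, $q_2=(b-|p|^2)^{1/2}$, and $p^\bot=\nu\times p$. The space $V_\pm(p)$ is spanned by the real vectors $X_0\pm q_1X_1$, $Y_0\pm q_2Y_1$, and $Z_0\pm q_2Z_1$, where
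$$
\begin{array}{ll}
X_0=(p,\ e_p),&X_1=(\nu,\ 2p\odot\nu),\\[1mm]
Y_0=(p^\bot,\ p\odot p^\bot),&Y_1=(0,\ p^\bot\odot\nu),\\[1mm]
Z_0=(-|p|^2\nu,\ (b-2|p|^2)\,p\odot\nu),\quad&Z_1=(p,\ p\odot p-|p|^2\nu\odot\nu),
\end{array}
$$
and $e_p=p\odot p+(a-|p|^2)\,\nu\odot\nu$. The functions $1,q_1,q_2,q_1q_2$ are linearly independent over the polynomials in $p$. So (5.2) gives the polynomial identities
$$
Q(X_i,Y_j)=Q(X_i,Z_j)=0\qquad(i,j=0,1),
\eqno{(8.2)}
$$
$$
Q(X_0,X_0)=q_1^2Q(X_1,X_1),\qquad Q(Y_0,Y_0)=q_2^2Q(Y_1,Y_1).
\eqno{(8.3)}
$$

The identity $Q(X_1,Z_0)=0$ reads $2(b-2|p|^2)\,c(p\odot\nu,p\odot\nu)=r|p|^2$. Comparing degrees, we see that $r=0$ and that $c$ vanishes on $K\times K$, where $K=\nu^\bot\odot\nu$. Next, $Q(X_0,Y_1)=Q(X_0,Z_0)=0$ gives $c(e_p,K)=0$. Comparing degrees again, we get $c(\nu\odot\nu,K)=c(p\odot p,K)=0$. Thus $K$ lies in the kernel of $c$, and the right-hand sides of (8.3) vanish.

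The first identity in (8.3) now gives
$$
c(\nu\odot\nu,\nu\odot\nu)=c(\nu\odot\nu,p\odot p)=c(p\odot p,p\odot p)=0.
$$
The matrices $p\odot p^\bot$ exhaust the trace-free symmetric matrices on $\nu^\bot$. By the second identity in (8.3), $c$ vanishes on pairs of such matrices. Finally, write $p\odot p=|p|^2I'/2+t_p$, where $I'$ is the identity of $\nu^\bot$ and $t_p$ is trace-free. Then $|p|^2c(I',I')/4+c(I',t_p)=0$. Replacing $p$ by $p^\bot$ changes the sign of $t_p$, so both terms vanish. Hence $c=0$, and the theorem is proved.

\end{document}
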